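\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\Hm}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Threshold solutions without self-similar asymptotics for the focusing cubic wave equation in 3D\footnote{MSC classes: 35L71, 35B40, 35B44}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

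\begin{abstract}
We study the equation $\partial_t^2u-\Delta u=u^3$ in three space dimensions, with data in the critical space $\dot H^{1/2}\times\dot H^{-1/2}$ and without symmetry. Duyckaerts and Negro conjectured that a global solution with finite energy either scatters or approaches a self-similar solution. We disprove this conjecture. We first show that the solutions which approach the family of Lorentz transforms of $\sqrt2/t$ form a Lipschitz hypersurface, with scattering on one side and ODE blow-up on the other. We then show that for a generic solution on this hypersurface, every member of the family is a limit of rescalings of the solution. The proof also gives the stability of ODE blow-up under non-radial perturbations in the critical space. The main tool is a transformation $\bT$ which turns $\sqrt2/t$ into a stationary solution on the hyperbolic space. The centre of this stationary solution can be moved arbitrarily far by an arbitrarily small incoming wave.
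\end{abstract}

\section{Introduction}

Let $\cH^s=\dot H^s\times\dot H^{s-1}(\Rm^3)$. The focusing cubic wave equation
\[
 \left\{\begin{array}{ll} \partial_t^2u-\Delta u=u^3, & (t,x)\in\Rm_+\times\Rm^3;\\
 (u,u_t)|_{t=0}=(u_0,u_1) & \end{array}\right.\quad (CP1)
\]
is locally well-posed in the critical space $\cH^{1/2}$, and additional $\cH^1$ regularity persists; see \cite{ls}. A solution scatters in $\cH^{1/2}$ if it belongs to $L^4(\Rm_+\times\Rm^3)$, as is the case for small data. Large solutions may blow up like the ODE solution $\sqrt2/(T-t)$. The following is known about these two behaviours and the threshold between them.
\begin{itemize}
\item Bizo\'n and Zengino\u{g}lu \cite{bz} found numerically that radial threshold solutions are global and approach $\pm\sqrt2/t$. For data prescribed on a hyperboloid, Donninger and Zengino\u{g}lu \cite{dz} constructed a manifold of codimension four of solutions approaching $\sqrt2/t$. In the same setting Burtscher and Donninger \cite{bd} constructed a manifold of codimension one on which each solution converges to a fixed Lorentz transform of $\sqrt2/t$.
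\item ODE blow-up is stable in $H^1\times L^2$; see \cite{ds} for radial data and \cite{bd} for general data. At the critical regularity, stability theorems for self-similar solutions have been proved for other wave equations under symmetry assumptions; see for instance \cite{don,ssw2}.
\item Radial solutions which stay bounded in $\cH^{1/2}$ scatter \cite{dl}. Duyckaerts and Negro \cite{dn} found explicit global solutions with data in $\cH^{1/2}\cap\cH^1$ which do not scatter and approach $\sqrt2/t$.
\end{itemize}
These examples led Duyckaerts and Negro to two conjectures on solutions with data in $\cH^{1/2}\cap\cH^1$. Conjecture 1 of \cite{dn} asserts in particular that for every global non-scattering solution $u$ there is a self-similar solution $S(t,x)=t^{-1}S(1,x/t)$ with
\begin{equation}\label{conj}
 \lim_{t\to+\infty}\|u(t)-S(t)\|_{L^3(\{|x|<t-\sqrt t\})}=0.
\end{equation}
Conjecture 2 asserts that the data of the solutions which converge to $S=\sqrt2/t$ form a submanifold of codimension one, which separates scattering from ODE blow-up.

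\paragraph{Main Results} We show that both conjectures are false as stated, and that the second one becomes true when the Lorentz parameter is allowed to depend on time. Let $\cC=\{t>|x|\}$. Let $\Hm=\{y=(y_0,y')\in\cC: y_0^2-|y'|^2=1\}$ be the hyperbolic space, with distance $d$ and origin $o=(1,0)$. In the cone $\cC$ and in a backward cone $P-\cC$ we use the transformations
\[
 (\bT u)(\tau,y)=e^\tau u(e^\tau y),\qquad (\bT_Pu)(\tau,y)=e^{-\tau}u(P-e^{-\tau}y),\qquad (\tau,y)\in\Rm\times\Hm .
\]
The Lorentz transforms of $\sqrt2/t$ and their images are
\[
 S_p(t,x)=\frac{\sqrt2}{p_0t-p'\cdot x},\qquad \bT S_p=Q_p(y)\doteq\frac{\sqrt2}{\cosh d(y,p)},\qquad p\in\Hm .
\]

\begin{definition}\label{def}
A function $v$ on $\Rm\times\Hm$ follows a locally Lipschitz path $\gamma:\Rm\to\Hm$ if
\[
 |\dot\gamma|\in L^4(\Rm),\qquad v-1_{\tau>0}\,Q_{\gamma(\tau)}\in L^4(\Rm\times\Hm).
\]
We let $\cM$ be the set of data whose solution $u$ exists for all $t\geq0$, belongs to $L^4(\{0<t<|x|\})$, and is such that $\bT u$ follows a path. We say that $u$ has ODE blow-up at $P$ if it exists in $(P-\cC)\cap\{t>0\}$ and $\bT_P(1_{t>0}u)$ follows a path.
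\end{definition}

A solution with ODE blow-up has an infinite $L^4$ norm on a bounded set, so its lifespan is finite. Throughout the paper $\cX$ is either $\cH^{1/2}$ or $\cH^{1/2}\cap\cH^1$, and we view $\cM$ as a subset of $\cX$.

\begin{theorem}[The threshold]\label{main1}
Let $\vec u_*\in\cM$. There exist $\vec\phi\in C_c^\infty\times C_c^\infty$, a closed complement $\cX_0$ of $\Rm\vec\phi$ in $\cX$, and a real Lipschitz function $H$ defined near $0\in\cX_0$ with $H(0)=0$, with the following property. For all small $(\xi,\mu)\in\cX_0\times\Rm$, the data $\vec u_*+\xi+\mu\vec\phi$
\begin{itemize}
\item give a global solution which scatters, if $\mu<H(\xi)$;
\item belong to $\cM$, if $\mu=H(\xi)$;
\item give a solution with ODE blow-up at some point, if $\mu>H(\xi)$.
\end{itemize}
In particular, $\cM$ is a Lipschitz submanifold of $\cX$ of codimension one.
\end{theorem}

\begin{theorem}[Failure of self-similar asymptotics]\label{main2}
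\begin{itemize}
\item[(a)] Smooth compactly supported data are dense in $\cM$. For such data $\bT u$ follows a constant path.
\item[(b)] For all data in a dense $G_\delta$ subset of $\cM$ and for every $p\in\Hm$, there is a sequence $\lambda_j\to+\infty$ such that
\[
 \lambda_ju(\lambda_jt,\lambda_jx)\to S_p(t,x)\quad\hbox{in } L^4_{loc}(\cC).
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Stability of ODE blow-up]\label{main3}
Assume that $(u_0,u_1)=(\sqrt2,\sqrt2)+(w_0,w_1)$ for $|x|<2$, where $\eps=\|(w_0,w_1)\|_{\cH^{1/2}}$ is sufficiently small. Then $u$ has ODE blow-up at a point $P=(T,0)$, with a path $\gamma$ such that
\[
 |T-1|+\|\dot\gamma\|_{L^4}+\|\bT_Pu-Q_{\gamma(\tau)}\|_{L^4(\{t>0\})}\lesssim\eps .
\]
\end{theorem}

\begin{remark}
The set $\cM$ is not empty. By Theorem 2 of \cite{dn}, the explicit solutions mentioned above satisfy $\|u(t)-\frac{\sqrt2}{t}1_{|x|\leq t}\|_{L^4}\lesssim t^{-1/2}$, so their data belong to $\cM$.
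\end{remark}

\begin{remark}
The limit \eqref{conj} implies $\lambda u(\lambda t,\lambda x)\to S$ in $L^3_{loc}(\cC)$ as $\lambda\to\infty$. Thus the solutions in Theorem \ref{main2}(b), which are global and do not scatter, disprove Conjecture 1. Near the explicit solutions of \cite{dn}, the set in Conjecture 2 is a meagre subset of $\cM$. There are therefore arbitrarily short segments which join scattering data to blow-up data and miss this set. This disproves Conjecture 2.
\end{remark}

\begin{remark}
If $v$ is radial and follows $\gamma$, then comparison with the reflected path shows that it also follows the constant path $o$. Our proof of Theorem \ref{main1} can then be carried out among radial functions, with all centres equal to $o$. Hence the radial version of Conjecture 2 is true, if convergence to $\sqrt2/t$ is measured by the space-time norm of Definition \ref{def}. We make no claim about global solutions far from $\cM$.
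\end{remark}

\paragraph{The idea} The transformation $\bT$ was used by Tataru \cite{tataru} to prove weighted Strichartz estimates. Our starting point is the work of Shen \cite{shen} on large solutions of the defocusing equation. He treats the exterior of a light cone perturbatively, and uses hyperbolic coordinates to turn its interior into a new evolution problem with better global estimates. Dodson \cite{dodson} later used these coordinates for radial defocusing solutions in the critical space. We apply the same splitting to the focusing equation.
\begin{itemize}
\item The function $v=\bT u$ solves $v=f+\bK(v^3)$. The operator $\bK$ has an exponentially decaying memory. The initial data and the exterior of the cone enter only through $f\in L^4(\Rm\times\Hm)$.
\item The linearization at $Q_p$ has one unstable mode and three resonances at zero. The unstable mode leads to two explicit solutions, of which one scatters and the other blows up.
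\item The resonances give, on average, a first order law $\dot\gamma\approx c\,\nabla_\gamma\int_\Hm fQ_\gamma^3$. A free wave which has size $\eps$ during a $\tau$-interval of length $1/\eps$ therefore moves $\gamma$ by a distance of order one, although its $\cH^{1/2}$ norm can be $O(\eps^{1/2})$.
\end{itemize}
Ejection, shooting and cone conditions are standard in the theory of centre-stable manifolds; see \cite{ns}. The use of slowly decaying tails to drive a modulation parameter appears in the work of Gustafson, Nakanishi and Tsai \cite{gnt} on the harmonic map heat flow. For the energy-critical wave equation, Chen, Holmer and Shen \cite{chs} recently used radiation to change the shape of a sign-changing soliton.

\paragraph{The structure of this paper} Section 2 contains the local theory and the properties of $\bT$. Section 3 deals with the linearized equation. In Section 4 we classify the solutions of the transformed equation with a small forcing term. The three theorems are proved in Section 5.

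\section{Preliminary Results}

\subsection{Notations}

\paragraph{Norms} The symbol $\|\cdot\|$ denotes the space-time $L^4$ norm. For functions on $\Rm\times\Hm$ and $k\in\mathbb Z$ we set $I_k=[k,k+1]$ and $|w|_k=\|w\|_{L^4(I_k\times\Hm)}$. For functions on $\Hm$ we write $\|g\|_q$ for the $L^q$ norm and $\langle g_1,g_2\rangle=\int_\Hm g_1g_2$. The notation $A\lesssim B$ means $A\leq CB$ for a constant $C$.

\paragraph{Symmetries} Polar coordinates on $\Hm$ are given by $y=(\cosh s,\omega\sinh s)$. Under $\bT$, dilations become translations in $\tau$ and Lorentz transformations become isometries of $\Hm$. To work \emph{in the frame $p$} means to apply an isometry which sends $p$ to $o$.

\subsection{Local theory}

Let $\bE$ be the convolution with the forward fundamental solution of $\partial_t^2-\Delta$, which is a positive measure. If $\ell$ is the free wave with data $(u_0,u_1)$, then (CP1) means $u=\ell+\bE(1_{t>0}u^3)$. We recall the Strichartz estimates \cite{strichartz}
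\begin{equation}\label{str}
 \|\ell\|\lesssim\|(u_0,u_1)\|_{\cH^{1/2}},\qquad \|\bE F\|\lesssim\|F\|_{L^{4/3}(\Rm^{1+3})}.
\end{equation}

\begin{lemma}\label{local}
(a) If $q\in L^2(\Rm^{1+3})$ and $h\in L^4(\Rm^{1+3})$, then $z=h+\bE(qz)$ has a unique solution in $L^4$, and $\|z\|\leq C(\|q\|_{L^2})\|h\|$. If $h$ vanishes in a backward light cone, so does $z$. If $q,h\geq0$, then $z\geq0$.

(b) Let $\Omega\subset\Rm^{1+3}$ be measurable and $\ell\in L^4(\Omega)$. The equation $u=\ell+\bE(1_\Omega u^3)$ has at most one solution in $L^4(\Omega)$. The set of $\ell$ for which it has one is open, and the map $\ell\mapsto u$ is smooth and order preserving.
\end{lemma}

\begin{proof}
Divide the time axis into finitely many intervals on which the $L^2$ norm of $q$ is small. By \eqref{str} the Neumann series converges on each interval in turn, and (a) follows. The difference of two solutions $u,\tilde u$ in (b) solves the equation in (a) with $q=1_\Omega(u^2+u\tilde u+\tilde u^2)\geq0$. This gives uniqueness and monotonicity. The rest follows from (a) and the implicit function theorem.
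\end{proof}

\subsection{A transformation}

Let $\rho$ be the Minkowski distance to the vertex, so that $\rho=e^\tau$ for $\bT$ and $\rho=e^{-\tau}$ for $\bT_P$. In both cases
\[
 (\partial_\tau^2-\Delta_\Hm-1)(\rho u)=\rho^3(\partial_t^2-\Delta)u,\qquad dx\,dt=\rho^4\,dy\,d\tau .
\]
In particular both transformations preserve the $L^4$ norm. The forward solution operator of $\partial_\tau^2-\Delta_\Hm-1$ is
\[
 (\bK F)(\tau)=\int_0^\infty K(r)F(\tau-r)\,dr,\qquad K(r)g(y)=\frac1{4\pi\sinh r}\int_{d(y,\cdot)=r}g .
\]
Here $K(r)=\sin(r\sqrt{-\Delta_\Hm-1})/\sqrt{-\Delta_\Hm-1}$. If $F$ is supported in the cone, then $\rho\,\bE F=\bK(\rho^3F)$ there. This holds for test functions by uniqueness, and in general by positivity of the kernels. Thus Lemma \ref{local} also applies to $\bK$.

\begin{proposition}[Tataru \cite{tataru}; see also \cite{ssw}]\label{disp}
For $r>0$ we have
\[
 \|K(r)g\|_4\lesssim\Big(\frac{1+r}{\sinh r}\Big)^{1/2}\|g\|_{4/3}.
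\]
\end{proposition}

\noindent Together with the Hardy--Littlewood--Sobolev inequality, this gives
\begin{equation}\label{mem}
 |\bK F|_n\lesssim\sum_{k\leq n}e^{-(n-k)/4}\|F\|_{L^{4/3}(I_k\times\Hm)} .
\end{equation}
It also shows that $\hat K(\lambda)=\int_0^\infty e^{-\lambda r}K(r)\,dr$ is a holomorphic family of operators $L^{4/3}\to L^4$ for ${\rm Re}\,\lambda>-1/2$. The kernel of $\hat K(\lambda)$ is $e^{-\lambda d}/(4\pi\sinh d)$.

\paragraph{Explicit solutions} A direct integration shows that $u=\sqrt2/(c-t)$ satisfies $u=\bE(u^3)$ for $t<c$. Applying $\bT_P$ with $P=0$, we find that
\[
 V_c(\tau,y)=\frac{\sqrt2}{\cosh s+ce^\tau}
\]
satisfies $V_c=\bK(V_c^3)$ as long as $ce^\tau>-1$. Let
\[
 Q=Q_o=V_0,\qquad W=3Q^2,\qquad Y=\frac1{\cosh^2s},\qquad Z=\nabla_pQ_p|_{p=o}=\frac{\sqrt2\,\omega\sinh s}{\cosh^2s}.
\]
Differentiation in $c$ and in $p$ gives $Y=\hat K(1)WY$ and $Z=\hat K(0)WZ$. By parity $\langle Y,Z_i\rangle=0$. We write $Y_p$ for the translate of $Y$ centred at $p$. The maps $p\mapsto Q_p\in L^4$ and $p\mapsto Y_p\in L^{4/3}\cap L^4$ are smooth, and $\|Q_p-Q_q\|_4\simeq\min\{d(p,q),1\}$.

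We also need the spherical function $\varphi_p(y)=d(y,p)/\sinh d(y,p)$, which belongs to $L^4$. Since $(\Delta_\Hm+1)\varphi_p=0$, its spherical mean about a point $q$ is $\varphi_p(q)\varphi_q$. Therefore
\begin{equation}\label{mean}
 \langle\varphi_p,Q_q^3\rangle=c_0\,\varphi_p(q),\qquad c_0=\langle\varphi_o,Q^3\rangle>0 .
\end{equation}

\section{The Linearized Equation}

In this section we study the operator $\cL w=w-\bK(Ww)$.

\begin{lemma}\label{spec}
Let ${\rm Re}\,\lambda\geq0$, and let $\zeta\in L^4(\Hm)$ be a nonzero solution of $\zeta=\hat K(\lambda)W\zeta$. Then either $\lambda=1$ and $\zeta$ is a multiple of $Y$, or $\lambda=0$ and $\zeta$ is a linear combination of $Z_1,Z_2,Z_3$.
\end{lemma}

\begin{proof}
Fix a spherical harmonic of degree $l$. For $g\in L^{4/3}$ let $\psi_g(s)/\sinh s$ be the corresponding coefficient of $\hat K(\lambda)g$. If $d(y_1,o)=s_1$, then the mean of $1/\sinh d(\cdot,y_1)$ over the sphere of radius $s$ about $o$ is $\min\{s,s_1\}/(\sinh s\sinh s_1)$. Hence
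\[
 |\psi_g(s)|\lesssim\int_\Hm\frac{\min\{s,s_1\}}{\sinh s_1}|g(y_1)|\,dy_1\leq\|\varphi_o\|_4\|g\|_{4/3}.
\]
Thus $\psi_g$ is bounded and tends to $0$ as $s\to0$. If ${\rm Re}\,\lambda=0$, then $e^{\lambda s}\psi_g(s)$ also has a limit as $s\to\infty$. This is clear from the kernel when $g$ has compact support, and follows in general from the bound above.

Now take $g=W\zeta$. Then $\psi=\psi_g$ solves the P\"oschl--Teller equation
\[
 -\psi''+\Big(\frac{l(l+1)}{\sinh^2s}-\frac6{\cosh^2s}+\lambda^2\Big)\psi=0 .
\]
Its behaviour at infinity forces $\psi$ to be a multiple of the solution which behaves like $e^{-\lambda s}$, namely
\[
 (\tanh s)^{l+1}(\cosh s)^{-\lambda}\,{}_2F_1\big(\nu_1,\nu_2;1+\lambda;\cosh^{-2}s\big),\qquad \nu_1=\frac{\lambda+l-1}2,\quad \nu_2=\frac{\lambda+l+4}2 .
\]
After multiplication by $s^l$, this solution tends to $\Gamma(1+\lambda)\Gamma(l+\frac12)/(\Gamma(\nu_1)\Gamma(\nu_2))$ as $s\to0$. If $\psi\neq0$, the limit must vanish. Since ${\rm Re}\,\nu_1\geq-1/2$ and ${\rm Re}\,\nu_2>0$, we get $\nu_1=0$. So $(l,\lambda)$ is $(0,1)$ or $(1,0)$, and these cases give $Y$ and $Z$.
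\end{proof}

\begin{proposition}\label{linear}
There are constants $\sigma\in(0,1/32)$ and $c_1,c_2>0$, and a linear operator $\bR$ with
\begin{equation}\label{Rbound}
 |\bR F|_n\lesssim\sum_{k\leq n}e^{-4\sigma(n-k)}|F|_k,
\end{equation}
such that the following holds. Let $\alpha(g)=c_1\langle g,WY\rangle$ and $\beta(g)=c_2\langle g,WZ\rangle$. Suppose that $w$ is defined for $\tau<N\leq\infty$, that the norms $|w|_k$ are bounded, and that $\cL w=F$. Then
\begin{equation}\label{dec}
 w=a(\tau)Y+b(\tau)\cdot Z+\bR F,\qquad a'=a+\alpha(F),\qquad b'=\beta(F).
\end{equation}
If $N=\infty$, then $a(\tau)=-\int_\tau^\infty e^{\tau-\tau'}\alpha(F(\tau'))\,d\tau'$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Consider $A(\lambda)=W^{1/2}\hat K(\lambda)W^{1/2}$ on $L^2(\Hm)$ for ${\rm Re}\,\lambda\geq-1/8$. These operators are compact, and their norms tend to $0$ as $|\lambda|\to\infty$. Indeed, by Proposition \ref{disp} it suffices to check this with $W^{1/2}\in L^4$ replaced by a test function $\chi$. In that case $\chi K(r)\chi$ is compact, norm continuous in $r$ and zero for large $r$, so the Riemann--Lebesgue lemma applies. By the analytic Fredholm theorem and Lemma \ref{spec}, we can choose $\sigma$ so that $0$ and $1$ are the only poles of $(I-A(\lambda))^{-1}$ in ${\rm Re}\,\lambda\geq-4\sigma$.

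The operators $A(0)$ and $A(1)$ are self-adjoint. At both points the form $-A'$ is positive definite on the kernel of $I-A$. At $\lambda=1$ this holds because $Y>0$ and $-\hat K'(1)$ has a positive kernel; we set $1/c_1=-\langle\hat K'(1)WY,WY\rangle$. At $\lambda=0$ the kernel of $-\hat K'(0)$ is $d/(4\pi\sinh d)$, so two applications of \eqref{mean} give
\[
 -\langle\hat K'(0)Q_p^3,Q_q^3\rangle=\frac{c_0^2}{4\pi}\varphi_p(q)=\frac{c_0^2}{4\pi}\Big(1-\frac{d(p,q)^2}6+\cdots\Big).
\]
Differentiating in $p_i$ and $q_j$ at $o$, we get $-\langle\hat K'(0)WZ_i,WZ_j\rangle=\delta_{ij}/c_2$ with $c_2=12\pi/c_0^2$. It follows that both poles are simple, and that
\[
 (I-A(\lambda))^{-1}W^{1/2}g=W^{1/2}\Big[\frac{\alpha(g)Y}{\lambda-1}+\frac{\beta(g)\cdot Z}\lambda\Big]+B(\lambda)W^{1/2}g,
\]
where $B(\lambda)$ is holomorphic and bounded on $L^2(\Hm)$ for ${\rm Re}\,\lambda\geq-4\sigma$. By the Paley--Wiener theorem, $B$ is the symbol of a causal operator $\mathbf B$ which is bounded on $e^{-4\sigma\tau}L^2(\Rm\times\Hm)$. Thus $\mathbf B$ satisfies the analogue of \eqref{Rbound} for the $L^2(I_k\times\Hm)$ norms.

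\emph{Step 2.} Suppose that $w$ vanishes for very negative $\tau$. By causality we may assume that $F$ has compact support in $\tau$. Then $w$ grows at most exponentially, because $\bK W$ has a small norm on $e^{\lambda\tau}L^4$ for large $\lambda$. The Laplace transform gives
\[
 W^{1/2}w=W^{1/2}(aY+b\cdot Z)+\mathbf BW^{1/2}F,
\]
where $a,b$ solve the equations in \eqref{dec}. We insert this into $w=F+\bK(Ww)$ and use the identities for $Y$ and $Z$. We obtain \eqref{dec} with
\begin{align*}
 \bR F={}&F+\bK W^{1/2}\mathbf BW^{1/2}F\\
 &+\int_0^\infty K(r)\Big[\big(a(\tau-r)-e^{-r}a(\tau)\big)WY+\big(b(\tau-r)-b(\tau)\big)\cdot WZ\Big]dr .
\end{align*}
The two differences depend only on $F$ and are bounded by $C\int_{\tau-r}^\tau\|F\|_4\,d\tau'$. So \eqref{Rbound} follows from Proposition \ref{disp} and \eqref{mem}.

\emph{Step 3.} In general we apply Step 2 to $1_{\tau>-j}w$, which has the forcing term $F_j=1_{\tau>-j}(F+\bK(1_{\tau<-j}Ww))$. By \eqref{mem} and \eqref{Rbound} we have $F_j\to F$ and $\bR F_j\to\bR F$ on bounded intervals as $j\to\infty$. Since $Y,Z_1,Z_2,Z_3$ are linearly independent, the coefficients converge as well. Finally, if $N=\infty$, then $a$ is bounded, and this gives the last formula.
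\end{proof}

\section{A Wave Equation with a Rough Forcing Term}

Let $f\in L^4(\Rm\times\Hm)$ vanish for $\tau<0$. We consider the problem
\[
 v=f+\bK(v^3),\qquad v=Q\ \hbox{ for }\tau<0.\qquad (CP2)
\]
We say that $v$ exists up to time $N$ if it belongs to $L^4([0,N]\times\Hm)$.

\subsection{Three types of solutions}

\begin{proposition}\label{tri}
There is a small constant $\theta>0$ such that every sufficiently small $f$ is of exactly one of the following types.
\begin{itemize}
\item[$(0)$] The solution is global, and there are points $\gamma_n\in\Hm$, equal to $o$ for $n<0$, with
\begin{equation}\label{trapped}
 m_n\doteq|v-Q_{\gamma_n}|_{n-1}+|v-Q_{\gamma_n}|_n\lesssim\sum_ke^{-\sigma|n-k|/2}|f|_k .
\end{equation}
\item[$(-)$] We have $v\in L^4(\Rm_+\times\Hm)$ and $\sup_{|I|=1}\|v\|_{L^4(I\times\Hm)}<2\|Q\|_4$.
\item[$(+)$] We have $\|\max\{v,0\}\|_{L^4(I\times\Hm)}>2\|Q\|_4$ for a unit interval $I$ on which $v$ exists.
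\end{itemize}
The types $(\pm)$ are open conditions on $f$. If $f$ is of type $(\pm)$, then after a translation in $\tau$ and an isometry, $v$ exists up to time $0$ and its equation for $\tau>0$ becomes
\begin{equation}\label{exit}
 v=f_*+\bK\big(1_{\tau<0}V_{\mp\theta}^3+1_{\tau>0}v^3\big),\qquad\|f_*\|\lesssim\|f\|^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
For small $f$ the types exclude each other. Openness follows from Lemma \ref{local}(b). Let $\eps=\|f\|>0$. As long as the solution exists and $m_n$ can be made small, we choose $\gamma_n$ to minimize $m_n$ and set
\begin{align*}
 &M_n=\sum_{k\leq n}e^{-\sigma(n-k)}m_k,\qquad \cE_n=M_n^2+\sum_{k\leq n+1}e^{-\sigma(n-k)}|f|_k,\\
 &a_n=\frac1{(e-1)\|Y\|_2^2}\int_{I_n}\langle v-Q_{\gamma_n},Y_{\gamma_n}\rangle\,d\tau .
\end{align*}
Note that $M_n=a_n=0$ for $n<0$, and that
\begin{equation}\label{step}
 d(\gamma_n,\gamma_{n+1})\lesssim m_n+m_{n+1}.
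\end{equation}

\emph{Step 1: one unit of time.} Assume that $v$ exists up to time $n+1$ and that $M_k$ is small for $k\leq n$. We work in the frame $\gamma_n$ and put $w=v-Q$. By \eqref{step} we have $|w|_k\lesssim e^{\sigma(n-k)}M_n$ for $k\leq n$, and these norms are also bounded. By \eqref{mem}, the term $\bK(1_{\tau<n+1}(v^3-Q^3))$ has norm $O(M_n)$ on $I_{n+1}$. Lemma \ref{local}(b) then shows that $v$ exists up to time $n+2$, with $|w|_{n+1}\lesssim M_n+|f|_{n+1}$. Consequently
\begin{equation}\label{eqw}
 \cL w=F\doteq f+\bK(3Qw^2+w^3),
\end{equation}
and $|F|_k\lesssim e^{2\sigma(n-k)}\cE_n$ for $k\leq n+1$. Proposition \ref{linear} gives, with $\bar a=a(n)$ and $\bar b=b(n)$,
\begin{equation}\label{expand}
 |w-\bar ae^{\tau-n}Y-\bar b\cdot Z|_k\lesssim e^{2\sigma(n-k)}\cE_n,\qquad k\leq n+1 .
\end{equation}
In particular $|\bar a|+|\bar b|\lesssim M_n+\cE_n$ and $a_n=\bar a+O(\cE_n)$. Since $\langle Y,Z_i\rangle=0$, replacing $\gamma_{n+1}$ by $\gamma_n$ in the definition of $a_{n+1}$ causes only a quadratic error. So $a_{n+1}=e\bar a+O(\cE_n)$. Using $\exp_o\bar b$ as a competitor for $\gamma_{n+1}$, we also get $m_{n+1}\lesssim|\bar a|+\cE_n$. We have proved
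\begin{equation}\label{system}
 |a_{n+1}-ea_n|\leq C\cE_n,\qquad M_{n+1}\leq e^{-\sigma}M_n+C(|a_n|+\cE_n).
\end{equation}
By induction, $M_{n+1}\lesssim\sqrt\eps$ as long as $|a_k|\leq\sqrt\eps$ for all $k\leq n$.

\emph{Step 2: $|a_n|\leq\sqrt\eps$ for all $n$.} In this case $v$ is global. The first inequality in \eqref{system} gives $|a_n|\lesssim\sum_{k\geq n}e^{n-k}\cE_k$. The second one then gives
\[
 M_n\lesssim\sum_ke^{-\sigma|n-k|}\cE_k\lesssim\sum_ke^{-3\sigma|n-k|/4}\big(|f|_k+\sqrt\eps M_k\big).
\]
We multiply by $e^{-\sigma|j-n|/2}$, sum over $n$ and absorb the last term. This proves \eqref{trapped}.

\emph{Step 3: there is a first $n$ with $|a_n|>\sqrt\eps$.} Now \eqref{expand} holds with $\cE_n\lesssim\eps$, $|\bar a|\simeq\sqrt\eps$ and $|\bar b|\lesssim\sqrt\eps$. We translate $n$ to $0$, pass to the frame $\exp_o\bar b$, and set $V=V_c$ with $c=-\bar a/\sqrt2$. By Taylor expansion, $|v-V|_k\lesssim\eps e^{2\sigma|k|}$ for $k<0$. Hence $z=1_{\tau>0}(v-V)$ solves
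\[
 \cL z=f_1+\bK\big(3(V^2-Q^2)z+3Vz^2+z^3\big),\qquad\|f_1\|\lesssim\eps .
\]
Define $\tau_*$ by $|c|e^{\tau_*}=\theta$, so that $\|V(\tau)-Q\|_4\lesssim\theta$ on $[0,\tau_*]$. By Proposition \ref{linear}, the inverse of $\cL$ on functions supported in $\tau\geq0$ is bounded in the norm $\sup_ke^{-3k/2}|\cdot|_k$. On $[0,\tau_*]$, the elements of a ball of radius $C\eps$ for this norm have $L^4$ norm $O(\eps e^{3\tau_*/2})=O(\eps^{1/4})$. If $\theta$ is a small absolute constant, the contraction principle therefore gives a solution $z$ in this ball. By \eqref{mem}, translating $\tau_*$ to $0$ yields \eqref{exit}, where the index of $V$ has the sign of $c$.

If $c>0$, we use that $0<V_\theta\leq Q$ and $V_\theta\in L^4(\Rm_+\times\Hm)$. By Lemma \ref{local}(b), $f$ is of type $(-)$ when $\eps$ is small. If $c<0$, we use that $V_{-\theta}$ is positive and that its $L^4$ norm on $[N-1,N]\times\Hm$ tends to infinity as $N\uparrow\log(1/\theta)$. The same lemma shows that $f$ is of type $(+)$.
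\end{proof}

\begin{remark}\label{path}
For $f$ of type $(0)$, let $\gamma$ be the piecewise geodesic path with $\gamma(n)=\gamma_n$. By \eqref{trapped}, \eqref{step} and Young's inequality we have $\|v-Q_{\gamma(\tau)}\|+\|\dot\gamma\|_{L^4}\lesssim\|f\|$.
\end{remark}

\subsection{A cone condition}

Consider the bounded linear functional $\Lambda(h)=\int_0^\infty e^{-\tau}\alpha(h(\tau))\,d\tau$ on $L^4$. Its density is positive for $\tau>0$.

\begin{proposition}\label{cone}
For every $\eta>0$ there is $\eps(\eta)>0$ with the following property. If $f$ is of type $(0)$, $\|f\|,\|h\|\leq\eps(\eta)$ and $\pm\Lambda(h)\geq\eta\|h\|>0$, then $f+h$ is of type $(\pm)$.
\end{proposition}

\begin{proof}
Suppose first that $f$ and $f+h$ are both of type $(0)$, with $\|f\|,\|h\|\leq\eps$. We claim that
\begin{equation}\label{flat}
 |\Lambda(h)|\lesssim\sqrt\eps\,\|h\| .
\end{equation}
Let $v,\tilde v$ be the two solutions, $z=\tilde v-v$ and $z_k=|z|_k$. The sequence $z_k$ is bounded and vanishes for $k<0$, so $J=\sup_ke^{-\sigma k}z_k$ is finite. By \eqref{trapped}, on any two consecutive intervals $z$ is within $O(\eps)$ of a function independent of $\tau$. Thus
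\begin{equation}\label{slow}
 |z_{k+1}-z_k|\lesssim\eps .
\end{equation}
Let us show that
\begin{equation}\label{incr}
 z_{n+1}\leq z_n+C\big(\|h\|+\sqrt\eps\,e^{\sigma n}J\big),\qquad n\geq-1 .
\end{equation}
If $z_n>\sqrt\eps$, this follows from \eqref{slow}. If $z_n\leq\sqrt\eps$, we work in the frame $\gamma_n$ associated with $v$, where
\[
 \cL z=F\doteq h+\bK\big((v^2+v\tilde v+\tilde v^2-W)z\big).
\]
By \eqref{trapped}, \eqref{step} and \eqref{slow}, the coefficient of $z$ has norm $O(\sqrt\eps(1+|k-n|))$ in $L^2(I_k\times\Hm)$. Hence
\begin{equation}\label{Fh}
 |F-h|_k\lesssim\sqrt\eps\,(1+|k-n|)e^{\sigma k}J .
\end{equation}
We apply Proposition \ref{linear} with $N=\infty$. It shows that on $I_n\cup I_{n+1}$ the function $z$ differs from $b(n)\cdot Z$ by $O(\|h\|+\sqrt\eps e^{\sigma n}J)$ in $L^4$. This proves \eqref{incr}.

Summing \eqref{incr}, we get $J\lesssim\|h\|+\sqrt\eps J$, and so $J\lesssim\|h\|$. Now take $n=-1$, so that the frame is $o$. Both $z$ and $F$ vanish for $\tau<0$, so $0=a(0)=-\Lambda(F)$. Together with \eqref{Fh} this proves \eqref{flat}.

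For small $\eps=\eps(\eta)$, it follows that $f+h$ is never of type $(0)$ when $h$ lies in one of the convex sets
\[
 \{h:\ 0<\|h\|\leq\eps,\ \pm\Lambda(h)\geq\eta\|h\|\}.
\]
By openness the type is constant on each set. If the set contains $h$, it also contains $\pm|h|$. By Lemma \ref{local}(b), the solution for $f+|h|$ is at least $v$, so it is not of type $(-)$. The solution for $f-|h|$ is at most $v$, so it is not of type $(+)$.
\end{proof}

\section{Proof of the Main Theorems}

\subsection{Proof of Theorem \ref{main3}}

Let $D=\{0<t<2-|x|\}$. By \eqref{str} and finite speed of propagation, it suffices to prove the following statement, in which $\ell$ need not be a free wave.

\begin{proposition}\label{ode}
If $\|\ell-\sqrt2(1+t)\|_{L^4(D)}\leq\eps$ and $\eps>0$ is small, then the solution of $u=\ell+\bE(1_{t>0}u^3)$ satisfies the conclusion of Theorem \ref{main3}.
\end{proposition}

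\begin{proof}
For $T$ near $1$, we extend the unknown $u$ by $\sqrt2/(T-t)$ for $t<0$. The equation becomes
\[
 u=1_{t>0}(\ell-\ell_T)+\bE(u^3),\qquad\ell_T=\sqrt2\,(T^{-1}+T^{-2}t).
\]
We apply $\bT_{(T,0)}$ and translate $\tau$ so that $\rho=Te^{-\tau}$. This gives (CP2) with a forcing term $f_T$. It depends continuously on $T$, since dilations are continuous in $L^4$. Moreover
\[
 f_T=(T-1)h_0+O_{L^4}\big(\eps+|T-1|^2\big),\qquad h_0=\bT_{(1,0)}\big(\sqrt2(1+2t)1_{t>0}\big)\geq0 .
\]
Since $\Lambda(h_0)>0$, Proposition \ref{cone} with $f=0$ shows that $f_{1\pm C\eps}$ is of type $(\pm)$ for a large constant $C$. The types $(\pm)$ are open, so $f_T$ is of type $(0)$ for some $T$ in between. We conclude by Remark \ref{path}, noting that $Q$ belongs to $L^4$ on $\{t<0,\ \tau>0\}=\{\cosh s>e^\tau>1\}$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{sec:manifold}

Let $u_*$ be the solution with data $\vec u_*\in\cM$, and let $v_*=\bT u_*$ follow the path $\gamma$. We write
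\[
 \Omega_{ext}=\{0<t<|x|\},\qquad\Omega_n=\Omega_{ext}\cup\{(t,x)\in\cC:\tau<n\}.
\]

\paragraph{Reduction to (CP2)} We have $u_*\in L^4(\Omega_n)$. By Lemma \ref{local}(b), data $\vec u$ near $\vec u_*$ have a solution $u\in L^4(\Omega_n)$ which depends smoothly on $\vec u$. Let $v=\bT u$ and define
\begin{equation}\label{fn}
 U=\ell+\bE(1_{\Omega_{ext}}u^3),\qquad f_n(\vec u)=1_{\tau>n}\Big[\bT U+\bK\big(1_{\tau<n}(v^3-Q_{\gamma(n)}^3)\big)\Big].
\end{equation}
We translate $n$ to $0$ and use the frame $\gamma(n)$. Then continuing $u$ beyond $\Omega_n$ is the same as solving (CP2) with the forcing term $f_n(\vec u)$. The map $f_n$ is smooth with values in $L^4$. By \eqref{mem} and dominated convergence,
\[
 \|f_n(\vec u_*)\|\lesssim\|\bT U_*\|_{L^4(\{\tau>n\})}+\sum_{j\geq1}e^{-j/4}|v_*-Q_{\gamma(n)}|_{n-j}\to0\qquad(n\to\infty).
\]
For large $n$ the term $f_n(\vec u_*)$ is of type $(0)$, since a solution which follows $\gamma$ is then of neither of the other types.

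\paragraph{A transversal direction} Let $g_0$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a large number $N$ put $g=g_0-g_0(e^{-N}\cdot)$ and
\[
 \phi(t,x)=\frac{g(t+|x|)-g(t-|x|)}{|x|}.
\]
This is a smooth free wave, and it vanishes in the backward cone with vertex $(1,0)$. We have
\[
 \bT\phi=\Theta(\tau)-\Theta(\tau-N),\qquad0\leq\Theta=\frac{g_0(e^{\tau+s})-g_0(e^{\tau-s})}{\sinh s}\in L^4(\Rm\times\Hm).
\]
Let $L_n$ be a Lorentz transformation with $L_no=\gamma(n)$, and let $\phi_n=e^{-n}\phi(e^{-n}L_n^{-1}\cdot)$. Its data $\vec\phi_n$ are smooth and compactly supported. The derivative of $f_n$ at $\vec u_*$ in the direction $\vec\phi_n$ is $h_n=1_{\tau>n}\bT z$, where
\[
 z=\phi_n+\bE(1_{\Omega_n}3u_*^2z).
\]
We claim that for a suitable $N$ there is $\eta>0$ such that, in the normalization above,
\begin{equation}\label{trans}
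 \Lambda(h_n)\geq2\eta\|h_n\|>0\qquad\hbox{for all large }n.
\end{equation}

The functions $\phi_n$ are bounded in $L^4$ and tend to $0$ uniformly, so $u_*^2\phi_n\to0$ in $L^{4/3}(\Omega_{ext})$. The interior of $\cC$ does not influence $\Omega_{ext}$. Hence Lemma \ref{local}(a) gives $\bE(1_{\Omega_{ext}}3u_*^2z)\to0$ in $L^4$.

Next, $z$ vanishes in the backward cone with vertex $e^n\gamma(n)$. Inside $\cC$ we may therefore restrict the potential $3v_*^2$ to the set
\[
 \Sigma_n=\{(\tau,y):\ 0<n-\tau\leq d(y,\gamma(n))\}.
\]
By H\"older's inequality, $d(y,\gamma(\tau))\geq(n-\tau)-\|\dot\gamma\|_{L^4}(n-\tau)^{3/4}$ on $\Sigma_n$. Since $v_*$ follows $\gamma$, the norms $\|v_*\|_{L^4(\Sigma_n)}$ are bounded uniformly in $n$.

We can now apply Lemma \ref{local}(a) with a constant $C$ independent of $n$ and $N$. First, $\|h_n\|\leq C\|\Theta\|+o(1)$. Second, the forcing term $\Theta\geq0$ contributes at least $\Lambda(\Theta)>0$ to $\Lambda(h_n)$, by positivity. The forcing term $\Theta(\cdot-N)$ contributes at most
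\[
 \Lambda(\Theta(\cdot-N))+C\|\Theta\|_{L^4(\{\tau<-N\})}
\]
in absolute value. This is smaller than $\Lambda(\Theta)/2$ for large $N$, which proves \eqref{trans}.

\paragraph{The graph} We fix $n$ so that \eqref{trans} holds and $\|f_n(\vec u_*)\|$ is much smaller than $\eps(\eta)$. Let $\vec\phi=\vec\phi_n$, choose a closed complement $\cX_0$, and write $f(\xi,\mu)=f_n(\vec u_*+\xi+\mu\vec\phi)$. Near the origin we have
\[
 f(\xi,\mu)-f(\xi',\mu')=(\mu-\mu')(h_n+o(1))+O(\|\xi-\xi'\|_\cX).
\]
By Proposition \ref{cone} there is therefore a constant $C_1$ with the following property. If $f(\xi',\mu')$ is of type $(0)$ and $\pm(\mu-\mu')>C_1\|\xi-\xi'\|_\cX$, then $f(\xi,\mu)$ is of type $(\pm)$.

We first use this with $(\xi',\mu')=(0,0)$. Since the types $(\pm)$ are open, for each small $\xi$ there is a number $H(\xi)$, with $|H(\xi)|\leq C_1\|\xi\|_\cX$, such that $f(\xi,H(\xi))$ is of type $(0)$. The same property now shows that $H$ is $C_1$-Lipschitz, and that $f(\xi,\mu)$ is of type $(\pm)$ when $\pm(\mu-H(\xi))>0$.

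\paragraph{Back to (CP1)} In case $(0)$ the solution belongs to $L^4(\Omega_k)$ for every $k$. So it is global, and its data lie in $\cM$ by Remark \ref{path}. In case $(-)$ we have $u\in L^4(\Rm_+\times\Rm^3)$, so $u$ scatters.

In case $(+)$ we apply the dilation and the Lorentz transformation which lead to \eqref{exit}. The function $V_{-\theta}$ is the image under $\bT$ of
\[
 u_\theta(t,x)=\frac{\sqrt2}{\theta t(\theta^{-1}-t)+\theta|x|^2}.
\]
Let $t_1=\theta^{-1}-\lambda$. As $\lambda\downarrow0$, the Cauchy data of $\lambda u_\theta(t_1+\lambda t,\lambda x)$ at $t=0$ converge smoothly to $(\sqrt2,\sqrt2)$ for $|x|\leq2$. Fix $\eps$ as in Proposition \ref{ode}. Then fix $\lambda$ so small that the free evolution of these data is within $\eps/2$ of $\sqrt2(1+t)$ in $L^4(D)$, and that $D'=(t_1,0)+\lambda D$ lies in $\{\rho>1\}$.

By \eqref{exit} and Lemma \ref{local}(b), $u$ exists for $\rho<t_1$, and $\|u-u_\theta\|_{L^4(\{1<\rho<t_1\})}\lesssim\|f_*\|$. In $D'$ the equation reads $u=\ell'+\bE(1_{t>t_1}u^3)$, where
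\[
 \ell'=\bT^{-1}\big[f_*+\bK(1_{\tau<0}V_{-\theta}^3)\big]+\bE\big(1_{\{\rho>1,\ t<t_1\}}u^3\big).
\]
Since $\rho\leq t$, the function $\ell'$ differs by $O(\|f_*\|)$ in $L^4(D')$ from the free wave which has the data of $u_\theta$ at $t_1$. We may assume that $n$ is so large, and the neighbourhood so small, that this difference is less than $\eps/2$. After rescaling, Proposition \ref{ode} gives ODE blow-up at a point $P\in D'$. In the rest of the backward cone of $P$ the solution belongs to $L^4$. Undoing the dilation and the Lorentz transformation completes the proof.

\subsection{Proof of Theorem \ref{main2}}

We fix $\vec u_*\in\cM$ and a small neighbourhood as in Subsection \ref{sec:manifold}, and denote the index chosen there by $n_0$. The norms $\|u\|_{L^4(\Omega_{n_0})}$ are bounded in this neighbourhood. From now on we use the original coordinates $(\tau,y)$, and constants may depend on $\vec u_*$ and $n_0$. The function $U$ in \eqref{fn} equals $u$ in $\Omega_{ext}$, so it solves the linear equation
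\begin{equation}\label{eqU}
 U=\ell+\bE(qU),\qquad q=1_{\Omega_{ext}}u^2\in L^2 .
\end{equation}

\begin{lemma}\label{decay}
Let $\ell_1$ be a free wave with smooth compactly supported data, let $q\in L^2$ be supported in $t>0$, and let $U_1=\ell_1+\bE(qU_1)$ for $t>0$. Then for $k\geq0$ and $r\geq1$
\[
 |\bT U_1|_k\lesssim e^{-k/8},\qquad\|U_1\|_{L^4(\{t+|x|>r\})}\lesssim r^{-1/16}.
\]
The constants depend only on $\|q\|_{L^2}$ and on bounds for the support and the derivatives of the data.
\end{lemma}

\begin{proof}
Let the data be supported in $|x|\leq R-1$, and put $\tilde\rho^2=(t+R)^2-|x|^2$. On the support of $U_1$ we have $\tilde\rho^2\geq t+|x|$, and in $\cC$ we have $\tilde\rho\geq\rho$. Applying \eqref{mem} in the cone with vertex $(-R,0)$, we get $\|\tilde\rho^{1/8}\bE F\|\lesssim\|\tilde\rho^{1/8}F\|_{L^{4/3}}$ for $F$ supported in that cone. The wave $\ell_1$ is $O((1+t)^{-1})$ and is supported in $|t-|x||\leq R$, so $\tilde\rho^{1/8}\ell_1\in L^4$. The proof of Lemma \ref{local}(a), carried out with this weight, gives $\tilde\rho^{1/8}U_1\in L^4$. Both estimates follow.
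\end{proof}

\paragraph{Compactly supported data} If $\vec u_1\in C_c^\infty\times C_c^\infty$ is close to $\vec u_*$, then by Theorem \ref{main1} we have $\vec u_1+\mu\vec\phi\in\cM$ for some small $\mu$. This proves the density in (a). For smooth compactly supported data in $\cM$, Lemma \ref{decay}, \eqref{mem} and \eqref{fn} give $|f_{n_0}|_k\lesssim e^{-k/8}$. By \eqref{trapped} and \eqref{step}, $m_k$ tends to zero and $\gamma_k$ converges, both at an exponential rate. This proves (a).

\paragraph{A category argument} For $p\in\Hm$ and $j\geq1$ let
\[
 \mathcal O(p,j)=\{\vec u\in\cM:\ |\bT u-Q_p|_k<1/j\hbox{ for some }k\geq j\}.
\]
This set is open in $\cM$ by Lemma \ref{local}(b). We show below that it is dense. By Theorem \ref{main1}, $\cM$ is a Baire space. So the intersection of the sets $\mathcal O(p,j)$, over all $j$ and a countable dense set of points $p$, is a dense $G_\delta$ set. For data in this intersection and any $p\in\Hm$, there are integers $k_j\to\infty$ with $\gamma(k_j)\to p$. Then $\bT u(k_j+\cdot)\to Q_p$ in $L^4$ on every bounded $\tau$-interval. This is (b) with $\lambda_j=e^{k_j}$.

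It remains to find elements of $\mathcal O(p,j)$ arbitrarily close to $\vec u_*$.

\paragraph{The incoming wave} Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and equal to a constant $\chi_\infty$ on $[2,\infty)$. We choose $\chi_\infty$ at the end. For small $\eps>0$ consider the free wave
\[
 \frac{\chi\big(\eps\log\big|t+|x|\big|\big)-\chi\big(\eps\log\big|t-|x|\big|\big)}{2|x|}.
\]
Its data are $(0,g_\eps)$ with $g_\eps=\eps|x|^{-2}\chi'(\eps\log|x|)$. By Hardy's inequality,
\[
 \|g_\eps\|_{\dot H^{-1/2}}+\|g_\eps\|_{L^2}\lesssim\big\||x|^{1/2}g_\eps\big\|_{L^2}\leq C_\chi\eps^{1/2}.
\]
Let $\ell_\eps$ be its image under a fixed Lorentz transformation which sends $o$ to $p$. Such a transformation acts boundedly on free waves in $\cH^{1/2}$ and in $\cH^1$, so the data $\vec\ell_\eps$ are $O(\eps^{1/2})$ in $\cX$. The wave $\ell_\eps$ vanishes for $|t|+|x|<c_pe^{1/\eps}$. With $d=d(y,p)$ we have, uniformly in $\tau$,
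\[
 \bT\ell_\eps=\frac{\chi(\eps(\tau+d))-\chi(\eps(\tau-d))}{2\sinh d}=\eps\chi'(\eps\tau)\varphi_p+O_{L^4(\Hm)}(\eps^2).
\]

Fix $\vec u_1\in C_c^\infty\times C_c^\infty$ as close to $\vec u_*$ as we wish. By Theorem \ref{main1}, for small $\eps$ there is $\mu_\eps$ such that
\[
 \vec u_\eps=\vec u_1+\mu_\eps\vec\phi+\vec\ell_\eps\in\cM,\qquad\|\vec u_\eps-\vec u_*\|_\cX\lesssim\|\vec u_1-\vec u_*\|_\cX+C_\chi\eps^{1/2}.
\]
For these data we split the solution of \eqref{eqU} as $U=U_1+U_2$. Here $U_1$ corresponds to the data $\vec u_1+\mu_\eps\vec\phi$, and $U_2=\ell_\eps+\bE(qU_2)$. Lemma \ref{decay} applies to $U_1$, uniformly in $\eps$ and $\chi$. By Lemma \ref{local}(a), $U_2$ has norm $O(\eps^{1/2})$ and vanishes for $t+|x|<c_pe^{1/\eps}$. Since $q=1_{\Omega_{ext}}(U_1+U_2)^2$, it follows that
\[
 \|U_2-\ell_\eps\|\lesssim\big(\|U_1\|_{L^4(\{t+|x|>c_pe^{1/\eps}\})}+\|U_2\|\big)^2\|U_2\|\leq C_\chi\eps^{3/2}.
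\]
Therefore $f=f_{n_0}(\vec u_\eps)$, which is of type $(0)$, satisfies
\begin{equation}\label{force}
 |f-\eps\chi'(\eps\tau)\varphi_p|_k\leq Ce^{-k/8}+C_\chi\eps^{3/2},\qquad k\geq n_0,
\end{equation}
where $C$ does not depend on $\chi$.

\paragraph{Motion of the centre} Let $v$, $\gamma_k$, $m_k$ and the path $\gamma$ be associated with $f$ as in Proposition \ref{tri} and Remark \ref{path}. Since $\chi'(\eps\tau)=0$ for $\tau\leq1/\eps$, the estimates \eqref{trapped} and \eqref{force} give $\sum_{k\leq2/(3\eps)}m_k\leq C+o(1)$ as $\eps\to0$. Hence there is $R_0$, independent of $\chi$, such that
\begin{equation}\label{start}
 d\big(\gamma(1/(2\eps)),p\big)\leq R_0
\end{equation}
for small $\eps$. From now on constants may depend on $\chi$. We have $|f|_k+m_k\lesssim\eps$ for $k\geq1/(4\eps)$. Thus the paths $\vartheta\mapsto\gamma(\vartheta/\eps)$ are uniformly Lipschitz on $[1/2,3]$. Along a sequence $\eps\to0$ they converge uniformly to a path $\bar\gamma$.

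To identify $\bar\gamma$, let $n$ be an integer with $1/2\leq\eps n\leq3$, and let $N=\lfloor\eps^{-1/4}\rfloor$. In the frame $\gamma_n$, the function $w=v-Q$ satisfies $|w|_k\lesssim\eps(1+|k-n|)$ for all $k$. For $k\geq1/(4\eps)$ this follows from \eqref{step}, and for smaller $k$ from the boundedness of $|w|_k$. The function $F$ in \eqref{eqw} therefore satisfies
\[
 |F-f|_k\lesssim\eps^2(1+|k-n|)^2 .
\]
By Proposition \ref{linear} we get $|w-b\cdot Z|_k\lesssim\eps$ for $n\leq k\leq n+N$, and $b$ varies by $O(\eps)$ on each of these intervals. On the other hand, write $\gamma_{n+N}=\exp_{\gamma_n}\delta$, where $|\delta|\lesssim\eps N$. Then $|w|_n\lesssim\eps$ and $|w-\delta\cdot Z|_{n+N}\lesssim\eps+|\delta|^2\lesssim\eps$. Comparing the two descriptions and using \eqref{force}, we obtain
\[
 \delta=\int_n^{n+N}\beta(F)\,d\tau+O(\eps)=\eps N\big(\chi'(\eps n)\beta(\varphi_p)+o(1)\big),
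\]
uniformly in $n$. Since $WZ$ is the gradient of $Q_q^3$ in $q$, the identity \eqref{mean} gives $\beta(\varphi_p)=c_0c_2\nabla\varphi_p(\gamma_n)$. As $\eps N\to0$, we conclude that
\[
 \bar\gamma'(\vartheta)=c_0c_2\,\chi'(\vartheta)\,\nabla\varphi_p(\bar\gamma(\vartheta)),\qquad1/2\leq\vartheta\leq3 .
\]

\paragraph{Completion of the proof} The point $\bar\gamma(3)$ is the image of $\bar\gamma(1/2)$ under the flow of $\nabla\varphi_p$ at time $c_0c_2\chi_\infty$. The function $s/\sinh s$ has a negative derivative for $s>0$, so this flow contracts the ball of radius $R_0$ about $p$ to its centre. By \eqref{start}, we can choose $\chi_\infty$, depending only on $R_0$ and $j$, so that $\|Q_{\bar\gamma(3)}-Q_p\|_4<1/(2j)$. For small $\eps$ in our sequence and $k=\lfloor3/\eps\rfloor\geq j$, we then have
\[
 |v-Q_p|_k\leq m_k+\|Q_{\gamma_k}-Q_p\|_4<1/j .
\]
Thus $\vec u_\eps\in\mathcal O(p,j)$. This proves that $\mathcal O(p,j)$ is dense in $\cM$, and completes the proof of Theorem \ref{main2}.

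\end{document}
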